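\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\poly}{\operatorname{poly}}

\title{List Decoding and List Recovery up to Capacity\\ for Explicit Reed--Solomon Codes over Large Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reed--Solomon codes with random evaluation points achieve list-decoding capacity with optimal list size. We consider the problem of finding such points explicitly. At constant rate, the deterministic constructions known to us need fields of doubly exponential size, so that even one symbol cannot be written down in polynomial time.

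We give a deterministic polynomial-time construction. For fixed $L$ and $\epsilon>0$, we exhibit $n$ points in a field of size $n^{O(Ln/\epsilon)}$ such that, for every rate $R$, the Reed--Solomon code on these points is list decodable from radius
\[
\frac{L}{L+1}(1-R-\epsilon)
\]
with list size $L$. Up to $\epsilon$, this is the generalized Singleton bound. In characteristic zero, and in characteristic at least $2^{O(n)}$, a union of constantly many intervals of integers has the same property. Over fields of size $2^{\poly(n)}$ we also obtain list recovery with constant list size, and proximity gaps with $O(n)$ exceptions, up to capacity.

The proof adapts the \emph{Wronskian zero count} that Shpilka and Tal use for sums of high powers. We arrange the evaluation points in small clusters, and prove an \emph{ABC-type inequality} in which simple roots inside a cluster are as expensive as one root of high multiplicity.
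\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

The \emph{Reed--Solomon code} of dimension $k$ on distinct points $\alpha_1,\ldots,\alpha_n$ of a field $\F$ is
\[
\RS_k(\alpha_1,\ldots,\alpha_n)=\{(f(\alpha_1),\ldots,f(\alpha_n)) : f\in\F[X],\ \deg f<k\}.
\]
Its rate is $R=k/n$. Its minimum distance is the largest possible at this rate, whichever points are chosen.

In \emph{list decoding} the choice of points matters. A code is $(\rho,L)$ list decodable if every Hamming ball of radius $\rho n$ contains at most $L$ codewords. It is $(\rho,L)$ \emph{average-radius} list decodable, which is stronger, if any $L+1$ distinct codewords have average distance more than $\rho n$ from any word. The largest radius compatible with small lists is $1-R$, the \emph{list-decoding capacity}. For a given list size, the generalized Singleton bound of Shangguan and Tamo~\cite{ST20} states that $\rho\le\frac{L}{L+1}(1-R)+o(1)$.

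Every Reed--Solomon code has short lists up to the Johnson radius $1-\sqrt R$, where the algorithm of Guruswami and Sudan applies~\cite{GS99}. Beyond it, structured evaluation sets can behave badly~\cite{BKR10}. This happens even in characteristic zero. On the $rs$-th roots of unity, the word $X^{ar}$ agrees in $ar$ places with each polynomial $X^{ar}-\prod_{\zeta\in A}(X^r-\zeta)$, where $A$ is a set of $a$ of the $s$-th roots of unity. These polynomials have degree at most $(a-1)r$, so a gap $\eta\approx 1/s$ to capacity allows lists of size $2^{\Omega(1/\eta)}$.

Random points avoid all such coincidences, and approach the generalized Singleton bound~\cite{BGM23,GZ23,AGL24}. The proofs take a union bound over exponentially many agreement patterns, and do not identify any good set. Finding one explicitly is a well-known open problem of this line of work.

The problem can be read as a question about polynomial identities, since each agreement pattern gives a determinant in $\alpha_1,\ldots,\alpha_n$ that must not vanish. We approach it with an idea from the work of Shpilka and Tal~\cite{ST26} on identity testing and reconstruction for sums of powers. High powers force many zeros on a Wronskian, and the degree of the Wronskian limits how many it can have. Codewords of a Reed--Solomon code agree only to first order, so there are no high powers to start with. Our contribution is a choice of points for which the same count goes through.

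\subsection{Our Results}

Our evaluation sets are grids of constant width $m$. They are determined by fixed integers $y_1,\ldots,y_m$ and one field element $\theta$:
\begin{equation}\label{eq:points}
\alpha_c=i+\theta y_j,\qquad\text{where } c=(i-1)m+j,\quad 1\le j\le m,\quad 1\le c\le n .
\end{equation}

\begin{theorem}\label{thm:main}
Let $L\ge1$ be an integer and let $0<\epsilon<1$ be rational. One can compute from $L,\epsilon$ constants $m,n_0,C$ and positive integers $y_1<\cdots<y_m$ with the following property. Let $n\ge n_0$, and assume one of the following.
\begin{enumerate}
\item $\F=\F_p(\theta)$ is a finite field, $p\ge n$, and $[\F:\F_p]\ge 2Ln/\epsilon$.
\item $\theta$ is a prime number in $[n,2n]$, and $\F$ has characteristic zero or larger than $2^{Cn}$.
\end{enumerate}
Then the points \eqref{eq:points} are distinct, and for every $k=Rn\in[n]$ the code $\RS_k(\alpha_1,\ldots,\alpha_n)$ is
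$\left(\frac{L}{L+1}(1-R-\epsilon),\,L\right)$ average-radius list decodable.
\end{theorem}

In the first case we may take $p\le 2n$. An irreducible polynomial of degree $e$ over $\F_p$ can be found deterministically in time $\poly(p,e)$~\cite{Sho90}. Choosing $L=\lceil(1-R)/\eta\rceil$ and $\epsilon=\eta/(L+1)$ therefore gives the following.

\begin{corollary}\label{cor:capacity}
Fix rational $R,\eta\in(0,1)$. A deterministic algorithm, given a sufficiently large $n$, outputs in time $\poly(n)$ a finite field and $n$ points in it, such that every Reed--Solomon code of rate at most $R$ on these points is $(1-R-\eta,\lceil(1-R)/\eta\rceil)$ list decodable.
\end{corollary}

We know of no earlier polynomial-time construction of Reed--Solomon codes that achieve capacity with list size independent of $n$. Our second theorem shows that a larger extension field gives two further properties of random Reed--Solomon codes.

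\begin{theorem}\label{thm:second}
Let $\ell\ge2$ be an integer and let $0<\eta<1$ be rational. One can compute constants $m,n_0,C$ and integers $y_1,\ldots,y_m$ with the following property. Let $\F=\F_p(\theta)$ be finite, with $p\ge n\ge n_0$ and $[\F:\F_p]\ge n^C$. Then for every $k\in[n]$ the code $\RS_k$ on the points \eqref{eq:points} satisfies:
\begin{enumerate}
\item \emph{(List recovery.)} For any sets $Z_1,\ldots,Z_n\subseteq\F$ of size at most $\ell$, at most $(\ell/\eta)^{2\ell/\eta}$ codewords have their $c$-th symbol in $Z_c$ for $k+\eta n$ or more indices $c$.
\item \emph{(Proximity gap.)} For any $u_0,u_1\in\F^n$, all but at most $n\eta^{-4/\eta}$ elements $z\in\F$ have the following property. If $u_0+zu_1$ agrees with a codeword on a set $S$ of size at least $k+\eta n$, then each of $u_0,u_1$ agrees with a codeword on $S$.
\end{enumerate}
\end{theorem}

\begin{remark}
The symbols in Corollary~\ref{cor:capacity} have $O(n\log n)$ bits. We thus settle the explicit construction problem in the sense of deterministic polynomial time, but not its stronger form that asks for a field of polynomial size. The results bound list sizes, and we give no new decoding algorithm. We make no attempt to estimate $n_0$.
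\end{remark}

\subsection{Prior Work and Related Codes}

\subsubsection{Reed--Solomon Codes}

Rudra and Wootters~\cite{RW14} showed that random evaluation points can beat the Johnson bound. After further progress~\cite{ST20,GLSTW21}, Brakensiek, Gopi and Makam~\cite{BGM23} proved that generic points meet the generalized Singleton bound exactly. This gives a randomized construction over fields of size exponential in $n$. With a slack of $\epsilon$, Guo and Zhang~\cite{GZ23} reduced the field size to $O(n^2)$, and Alrabiah, Guruswami and Li~\cite{AGL24} reduced it to $O(n)$. List recovery and proximity gaps for random points are treated in~\cite{LMS25,GG25}.

Deterministic constructions have required far larger fields. Those of Shangguan and Tamo~\cite{ST20} and of Roth~\cite{Roth22} concern small values of $L$. Brakensiek, Dhar and Gopi~\cite{BDG23} handle every $L$, with field size $n^{(Lk)^{O(Lk)}}$. These codes meet the bound with no slack, but at constant rate all their fields are doubly exponential. Theorem~\ref{thm:main} removes one exponential at the cost of $\epsilon$.

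We also recall recent announcements, by Brakensiek, Chen, Putterman, Zhang and Zheng and by Jeronimo, of decoders approaching capacity for arbitrary points in prime fields.\footnote{We describe these from memory, and nothing below depends on them.} As we understand them, their list sizes are polynomial in $n$. The example above shows that list size $O(1/\eta)$ cannot hold for arbitrary points.

Con, Shpilka and Tamo~\cite{CST23} applied the ABC theorem for polynomials to Reed--Solomon codes against insertions and deletions. They use it to make all monomials of a determinant independent, and their field is doubly exponential in $k$.

\subsubsection{Folded and Multiplicity Codes}

Explicit codes achieving capacity are known once the code is modified. Folded Reed--Solomon codes~\cite{GR08} and multiplicity codes group several evaluations into one symbol, and Berman, Shany and Tamo~\cite{BST24} pass to a subcode. Constant list sizes for the first two families are due to Kopparty, Ron-Zewi, Saraf and Wootters~\cite{KRSW18}.

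Chen and Zhang~\cite{CZ25} proved that these two families approach the generalized Singleton bound. They rely on the subspace designs of Guruswami and Kopparty~\cite{GK16}, which are analyzed with Wronskians. These two papers are the closest to ours in technique. In their setting one agreement already supplies a root of high order, or a long progression of roots. In ours, each evaluation can be corrupted separately.

\subsection{Proof Overview}

Suppose that $f_0,\ldots,f_L$ are all close to one word. Let $U$ be the span of their differences, and put $b=\dim U$. The polynomials that match the word at $\alpha_c$ determine a subspace $V_c\subseteq U$ vanishing at $\alpha_c$. Standard combinatorics reduces Theorem~\ref{thm:main} to an inequality of the form
\begin{equation}\label{eq:goal}
\sum_{c=1}^n\dim V_c< b(k+\epsilon n).
\end{equation}
For arbitrary $V_c$ this is false, because vanishing at a point is only one linear condition. What helps is that the $V_c$ take at most $2^{L+1}$ different values, which we call \emph{types}.

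\paragraph{High powers.}
If every polynomial in a subspace $V\subseteq U$ is divisible by $(X-a)^\mu$, then the Wronskian $W(U)$ has about $\mu\dim V$ zeros at $a$. It has fewer than $bk$ zeros in total. This comparison underlies the Mason--Stothers theorem~\cite{Sto81,Mas84}, and Shpilka and Tal use it to control the high-order roots in a span of powers~\cite[Section 4.2]{ST26}. It would give \eqref{eq:goal} if the points of each type could be merged.

\paragraph{A single cluster.}
For $m$ generic points, merging is legitimate. Grassmannians are projective, so a configuration of subspaces has a limit as the points collide. The resulting inequality bounds $\sum\dim V_j$ by $\deg W(U)$, with an error independent of $m$. As $m$ is a constant, fixed integers $y_1,\ldots,y_m$ are generic enough.

\paragraph{Many clusters.}
Next we place a shrunken copy $i+ty_1,\ldots,i+ty_m$ of this tuple around each integer $i$, where $t$ is small in a non-archimedean sense. We rescale each cluster separately and reduce the whole space $U$ there. This preserves the dimension of every subspace, even when individual polynomials become proportional. The single-cluster inequality then locates about $\sum\dim V_c$ zeros of $W(U)$ near the cluster. Different clusters account for different zeros, and \eqref{eq:goal} follows.

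Reducing a linear series on each component of a degeneration is the method of limit linear series of Eisenbud and Harris~\cite{EH86}. The use of a constant-size inner code is in the spirit of~\cite{JMST25}, where the copies are combined by an expander.

\paragraph{Finite fields.}
The points have degree one in $t$, so each relevant determinant has degree $O(n^2)$. An element $\theta$ of larger degree over $\F_p$ is a root of none of them, however many there are. Counting the multiplicity of $\theta$ as a root lowers the required degree to $O(n)$.

\subsection{Organization}

Section~\ref{sec:prelim} collects the facts we need about Wronskians, valuations and varieties. Section~\ref{sec:abc} contains the construction and the main inequality. Theorem~\ref{thm:main} is proved in Section~\ref{sec:ld}, and Theorem~\ref{thm:second} in Section~\ref{sec:lr}.

\section{Preliminaries}\label{sec:prelim}

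We write $[n]=\{1,\ldots,n\}$, and $\F[X]_{<k}$ for the polynomials of degree less than $k$. All spaces of polynomials are finite dimensional. A space \emph{vanishes} at a point if all its members do. A sequence of subspaces has \emph{at most $T$ types} if it contains at most $T$ distinct nonzero subspaces.

\subsection{The Wronskian}

Let $U\subseteq\F[X]$ have dimension $b\ge1$. Its nonzero members have exactly $b$ different degrees $\delta_1<\cdots<\delta_b$. The \emph{weight} of $U$ is
\[
w(U)=\sum_{s=1}^b\bigl(\delta_s-(s-1)\bigr).
\]
Each summand is nonnegative, so $\delta_b<w(U)+b$. If $U\subseteq\F[X]_{<k}$ then $w(U)<bk$.

Given a basis $g_1,\ldots,g_b$ of $U$, let $W(U)=\det\bigl(g_s^{(u)}\bigr)_{0\le u<b,\ s\in[b]}$, where $g^{(u)}$ is the $u$-th derivative. A change of basis multiplies $W(U)$ by a nonzero scalar. The next lemma is classical; compare~\cite{GK16,ST26}.

\begin{lemma}\label{lem:wronskian}
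Assume that the characteristic of $\F$ is zero or larger than $\delta_b$.
\begin{enumerate}
\item $W(U)$ is nonzero and has degree $w(U)$.
\item If $(X-a)^\mu$ divides all members of a subspace $V\subseteq U$, then $\ord_aW(U)\ge(\mu-b+1)\dim V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $g_s$ monic of degree $\delta_s$. Then $\deg g_s^{(u)}\le\delta_s-u$, so $\deg W(U)\le w(U)$. The coefficient of $X^{w(U)}$ is
\[
\det\bigl(\delta_s(\delta_s-1)\cdots(\delta_s-u+1)\bigr)_{u,s}=\prod_{s<s'}(\delta_{s'}-\delta_s)\ne0 .
\]
For the second part we may assume $\mu\ge b$. Extend a basis of $V$ to a basis of $U$. Each of the first $\dim V$ columns is divisible by $(X-a)^{\mu-b+1}$.
\end{proof}

\subsection{Reduction of Subspaces}

Let $\cO$ be a discrete valuation ring with valuation $v$, fraction field $K$ and residue field $\kappa$. A bar denotes reduction modulo the maximal ideal. The \emph{reduction} of a $K$-subspace $U\subseteq K[Y]$ is the $\kappa$-space
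\[
\overline U=\{\bar g: g\in U\cap\cO[Y]\}\subseteq\kappa[Y].
\]
This operation preserves inclusions. It also preserves dimensions.

\begin{lemma}\label{lem:reduction}
$U$ has a basis in $\cO[Y]$ whose reduction is a basis of $\overline U$.
\end{lemma}

\begin{proof}
Say $U\subseteq K[Y]_{<k}$. The quotient of $\cO[Y]_{<k}$ by $U\cap\cO[Y]$ is finitely generated and torsion free, hence free. So an $\cO$-basis of $U\cap\cO[Y]$ extends to one of $\cO[Y]_{<k}$, and stays independent after reduction.
\end{proof}

\subsection{Tools from Algebra}

We use two standard facts about varieties over an algebraically closed field.

\begin{theorem}[{\cite[Theorem II.4.9]{Har77}}]\label{thm:closed}
Let $G$ be a projective variety and let $\mathcal X\subseteq G\times\mathbb A^m$ be closed, both defined over $\Q$. The projection of $\mathcal X$ to $\mathbb A^m$ is closed and is defined over $\Q$.
\end{theorem}

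\begin{theorem}[B\'ezout inequality, \cite{Hei83}]\label{thm:bezout}
The common zero set in $\mathbb A^s$ of any family of polynomials of degree at most $D$, where $D\ge1$, has at most $D^s$ irreducible components.
\end{theorem}

The following form of the Lefschetz principle lets us replace generic points by integers.

\begin{lemma}\label{lem:lefschetz}
Let $\Phi(y_1,\ldots,y_m)$ be a first-order formula in the language of rings. Suppose that it holds in every field of characteristic zero, at every tuple algebraically independent over $\Q$. Then one can compute a nonzero $P\in\Z[Y_1,\ldots,Y_m]$ such that, in every field, $P(y)\ne0$ implies $\Phi(y)$.
\end{lemma}

\begin{proof}
The field axioms and the statements $P(y)\neq0$, for all nonzero integer polynomials $P$, together imply $\Phi(y)$. By the completeness theorem there is a formal proof, which can be found by enumeration. Take the product of the finitely many polynomials that it uses.
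\end{proof}

Finally, the Smith normal form gives the following.

\begin{lemma}\label{lem:smith}
Let $M$ be a square matrix over a principal ideal domain, and let $\pi$ be a prime element. If the kernel of $M$ modulo $\pi$ has dimension at least $s$, then $\pi^s$ divides $\det M$.
\end{lemma}

\section{An ABC Inequality for Clustered Points}\label{sec:abc}

Throughout this section $L$ and $T$ are fixed positive integers.

\subsection{A Single Cluster}

\begin{definition}\label{def:good}
A tuple $(y_1,\ldots,y_m)$ is \emph{good} over a field $\kappa$ if the following holds. Let $U\subseteq\kappa[Y]$ have dimension $b\in[L]$. Let $V_1,\ldots,V_m\subseteq U$ be subspaces with at most $T$ types, such that $V_j$ vanishes at $y_j$ for each $j$. Then
\begin{equation}\label{eq:good}
\sum_{j=1}^m\dim V_j\le w(U)+Tb^2 .
\end{equation}
\end{definition}

It is important that \eqref{eq:good} involves the weight of $U$ and not its largest degree, because weights can be added over clusters.

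\begin{claim}\label{cla:generic}
If $\kappa$ has characteristic zero, then every tuple in $\kappa^m$ that is algebraically independent over $\Q$ is good.
\end{claim}

\begin{proof}
We may assume that $\kappa$ is algebraically closed. Let $U,V_1,\ldots,V_m$ be as in Definition~\ref{def:good}, and let $\delta_1<\cdots<\delta_b$ be the degrees in $U$. Number the types by $\tau=1,\ldots,T'$, where $T'\le T$. Let $d_\tau$ be the dimension of the $\tau$-th type, and let $J_\tau\subseteq[m]$ be the set of positions where it occurs.

Let $\mathcal X$ be the set of tuples $(U',V'_1,\ldots,V'_{T'},z)$ in which $z\in\kappa^m$, the spaces $U'$ and $V'_\tau$ are subspaces of $\kappa[Y]_{<\delta_b+1}$ of dimensions $b$ and $d_\tau$, and
\begin{enumerate}
\item[(a)] $\dim\bigl(U'\cap\kappa[Y]_{<\delta_s+1}\bigr)\ge s$ for every $s\in[b]$;
\item[(b)] $V'_\tau\subseteq U'$ for every $\tau$;
\item[(c)] $\prod_{j\in J_\tau}(Y-z_j)$ divides all members of $V'_\tau$, for every $\tau$.
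\end{enumerate}
These are closed conditions, defined over $\Q$, on a product of Grassmannians with $\mathbb A^m$. For (c), note that the remainder of $g$ modulo this monic polynomial is linear in $g$, with coefficients in $\Z[z]$.

The $y_j$ are distinct, so the given spaces form a point of $\mathcal X$ with $z=y$. By Theorem~\ref{thm:closed} and algebraic independence, $\mathcal X$ projects onto all of $\mathbb A^m$. In particular it has a point with $z_j=\tau$ for all $\tau$ and all $j\in J_\tau$.

At this point every member of $V'_\tau$ is divisible by the power $(Y-\tau)^{|J_\tau|}$. Condition (a) gives $w(U')\le w(U)$. Lemma~\ref{lem:wronskian} now yields
\[
\sum_\tau d_\tau\bigl(|J_\tau|-b+1\bigr)\le\sum_\tau\ord_\tau W(U')\le w(U')\le w(U).
\]
Since $\sum_\tau d_\tau|J_\tau|=\sum_j\dim V_j$ and $\sum_\tau d_\tau\le Tb$, this proves \eqref{eq:good}.
\end{proof}

\begin{corollary}\label{cor:integers}
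Given $L,T,m$, one can compute positive integers $y_1<\cdots<y_m<n_0$ such that $(y_1,\ldots,y_m)$ is good over every field whose characteristic is zero or at least $n_0$.
\end{corollary}

\begin{proof}
The left side of \eqref{eq:good} is at most $Lm$. A space violating \eqref{eq:good} therefore has weight less than $Lm$, and lies in $\kappa[Y]_{<Lm+L}$. Hence goodness is expressed by a first-order formula, which quantifies over the coefficients of boundedly many polynomials of bounded degree. By Claim~\ref{cla:generic}, Lemma~\ref{lem:lefschetz} applies and gives a polynomial $P$.

Take $y_j=2^{M^j}$, where $M\ge2$ exceeds both $\deg P$ and the sum of the absolute values of the coefficients of $P$. Distinct monomials of $P$ evaluate to distinct powers of $2^M$, and the largest one dominates. So $P(y)\ne0$. Any $n_0>\max(y_m,|P(y)|)$ will do.
\end{proof}

\subsection{Many Clusters}

\begin{construction}\label{con:points}
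Given $L,T$ and a rational $0<\epsilon<1$, set $m=\lceil4TL/\epsilon\rceil$. Take $y_1,\ldots,y_m$ and $n_0$ from Corollary~\ref{cor:integers}. For $n\ge n_0$ and $c\in[n]$, write $c=(i-1)m+j$ with $j\in[m]$, and define
\[
\alpha_c(t)=i+ty_j .
\]
The indices $c$ with a given $i$ form the $i$-th \emph{cluster}. There are $N=\lceil n/m\rceil$ clusters. Since $n\ge n_0>m$, we have $N<2n/m$, and so
\begin{equation}\label{eq:error}
TLN<\epsilon n/2 .
\end{equation}
\end{construction}

\begin{theorem}\label{thm:abc}
Use the notation of Construction~\ref{con:points}. Let $\cO$ be a discrete valuation ring with fraction field $K$, whose residue field $\kappa$ has characteristic zero or at least $n$. Let $t\neq0$ lie in the maximal ideal. Let $U\subseteq K[X]_{<n}$ have dimension $b\in[L]$. Let $V_1,\ldots,V_n\subseteq U$ be subspaces with at most $T$ types, such that $V_c$ vanishes at $\alpha_c(t)$ for each $c$. Then
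\[
\sum_{c=1}^n\dim V_c< w(U)+b\epsilon n/2 .
\]
\end{theorem}

\begin{proof}
For a subspace $V\subseteq U$ and $i\in[N]$, let $V^{[i]}\subseteq\kappa[Y]$ be the reduction of $\{f(i+tY):f\in V\}$. By Lemma~\ref{lem:reduction}, $\dim V^{[i]}=\dim V$.

Let $c=(i-1)m+j$. If $f\in V_c$, then $f(i+tY)$ vanishes at $y_j$. Hence $V_c^{[i]}$ is a subspace of $U^{[i]}$ that vanishes at $y_j$. As $c$ ranges over the $i$-th cluster these subspaces have at most $T$ types. If the last cluster is short, we pad it with zero subspaces. The tuple $y$ is good over $\kappa$, so
\begin{equation}\label{eq:local}
\sum_{c\text{ in cluster }i}\dim V_c\le w(U^{[i]})+Tb^2 .
\end{equation}

All degrees are below $n$, so Lemma~\ref{lem:wronskian} applies over both $K$ and $\kappa$. Scale $W=W(U)$ so that $W\in\cO[X]$ and $\overline W\ne0$.

\begin{claim}\label{cla:zeros}
For every $i\in[N]$ we have $w(U^{[i]})\le\ord_i\overline W$.
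\end{claim}

\begin{proof}
Put $\omega=w(U^{[i]})$ and $\mu=\ord_i\overline W$. Write $W(i+Z)=\sum_s a_sZ^s$. All $a_s$ lie in $\cO$, and $a_\mu$ is a unit.

Choose a basis of $\{f(i+tY):f\in U\}$ as in Lemma~\ref{lem:reduction}. By the chain rule, its Wronskian with respect to $Y$ equals
\[
\gamma\, W(i+tY)=\sum_s\gamma a_st^sY^s
\]
for some nonzero $\gamma\in K$. This polynomial lies in $\cO[Y]$. It reduces to $W(U^{[i]})$, which is nonzero of degree $\omega$. Thus its coefficient of $Y^\omega$ is a unit, and has the least valuation among all its coefficients. Consequently
\[
\omega\, v(t)\le v(a_\omega t^\omega)\le v(a_\mu t^\mu)=\mu\, v(t).
\]
As $v(t)>0$, we get $\omega\le\mu$.
\end{proof}

The integers $1,\ldots,N$ are distinct in $\kappa$. Hence Claim~\ref{cla:zeros} gives
\[
\sum_{i=1}^N w(U^{[i]})\le\deg\overline W\le\deg W=w(U).
\]
Summing \eqref{eq:local} over $i$, we obtain $\sum_c\dim V_c\le w(U)+Tb^2N$. The theorem follows from \eqref{eq:error}.
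\end{proof}

\section{List Decoding}\label{sec:ld}

In this section we use Construction~\ref{con:points} with $T=2^{L+1}$.

\subsection{Agreement Patterns}

A \emph{pattern} consists of a set $S$ with $2\le|S|\le L+1$ and subsets $E_1,\ldots,E_n\subseteq S$. Write $x_+=\max(x,0)$. The pattern is \emph{$\lambda$-connected} if, for every $b\ge1$ and every partition of $S$ into $b+1$ nonempty parts,
\begin{equation}\label{eq:connected}
\sum_{c=1}^n\bigl(\text{number of parts meeting }E_c\ -1\bigr)_+\ge b\lambda .
\end{equation}
This is the weak partition connectivity used in~\cite{GLSTW21,AGL24}. The next claim is taken from that line of work, and we include its proof.

\begin{claim}\label{cla:pattern}
Let $k=Rn$ and $\lambda=k+\epsilon n$. Suppose that $\RS_k(\alpha_1,\ldots,\alpha_n)$ is not $(\frac L{L+1}(1-R-\epsilon),L)$ average-radius list decodable. Then $\lambda\le n$. Moreover, there are a $\lambda$-connected pattern and distinct polynomials $(f_a)_{a\in S}$ of degree less than $k$, such that $f_a(\alpha_c)=f_{a'}(\alpha_c)$ whenever $a,a'\in E_c$.
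\end{claim}

\begin{proof}
There are distinct $f_0,\ldots,f_L$ and a word $z$ whose distances from the corresponding codewords add up to at most $L(n-\lambda)$. In particular $\lambda\le n$. Put $A_c=\{a:f_a(\alpha_c)=z_c\}$, so that $\sum_c|A_c|\ge n+L\lambda$.

For $S\subseteq\{0,\ldots,L\}$ let $h(S)=\sum_c(|A_c\cap S|-1)_+$. The full set satisfies $h(S)\ge(|S|-1)\lambda$. Choose a minimal $S$ of size at least two with this property, and set $E_c=A_c\cap S$. Every nonempty proper subset $P\subset S$ has $h(P)\le(|P|-1)\lambda$. For a partition $P_0,\ldots,P_b$ of $S$, the left side of \eqref{eq:connected} equals $h(S)-\sum_sh(P_s)$, which is at least $b\lambda$.
\end{proof}

Fix $k$ with $\lambda=k+\epsilon n\le n$, a $\lambda$-connected pattern, and an element $a_0\in S$. Put $\Delta=\lfloor\epsilon n/2\rfloor$, so that $k+\Delta\le n$. Set $g_{a_0}=0$, and let $g_a$, for the other $a\in S$, be unknown polynomials of degree less than $k+\Delta$. Consider the homogeneous linear system
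\begin{equation}\label{eq:system}
g_a(\alpha_c(t))=g_{a'}(\alpha_c(t))\qquad(c\in[n],\ a,a'\in E_c).
\end{equation}
It has at most $Ln$ scalar unknowns. The partition in the next proof follows Chen and Zhang~\cite{CZ25}.

\begin{claim}\label{cla:rank}
For $K$ and $t$ as in Theorem~\ref{thm:abc}, the system \eqref{eq:system} has no nonzero solution over $K$.
\end{claim}

\begin{proof}
Given a nonzero solution, put
\[
U=\Span\{g_a:a\in S\},\qquad V_c=\Span\{g_a-g_{a'}:a,a'\in E_c\}.
\]
Then $b=\dim U$ lies in $[L]$, the $V_c$ have at most $2^{L+1}$ types, and $V_c$ vanishes at $\alpha_c(t)$.

Choose a basis $g_{a_1},\ldots,g_{a_b}$ of $U$, and let $U_s$ be the span of its first $s$ members. Partition $S$ into the nonempty sets
\[
P_0=\{a:g_a=0\},\qquad P_s=\{a:g_a\in U_s\setminus U_{s-1}\}\quad(s\in[b]).
\]
Suppose that $E_c$ meets $r\ge1$ parts, and pick one element of $E_c$ in each. Subtract the polynomial of the lowest part from the other $r-1$ polynomials. The differences lie in distinct sets $U_s\setminus U_{s-1}$, so they are independent, and $\dim V_c\ge r-1$. Now \eqref{eq:connected} and Theorem~\ref{thm:abc} give
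\[
b\lambda\le\sum_c\dim V_c<b(k+\Delta)+b\epsilon n/2\le b\lambda,
\]
which is absurd.
\end{proof}

\subsection{Specialization to the Code}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The points \eqref{eq:points} are the $\alpha_c(\theta)$ of Construction~\ref{con:points}. We first check that they are distinct. In the first case, $1$ and $\theta$ are independent over $\F_p$, and $N,y_m\le p$. In the second case they are distinct positive integers, since $N\le\theta$. They are at most $C_0n$, where $C_0=2y_m+1$, so they remain distinct in $\F$ if $C\ge C_0$.

Suppose that the conclusion fails for some $k$. Take the pattern and the polynomials $f_a$ of Claim~\ref{cla:pattern}. For $0\le s\le\Delta$, the tuple
\[
g_a=X^s(f_a-f_{a_0})\qquad(a\in S)
\]
solves \eqref{eq:system} over $\F$ at $t=\theta$. As the $f_a$ are distinct, these $\Delta+1>\epsilon n/2$ solutions are linearly independent.

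\emph{The first case.} Regard $t$ as an indeterminate, and write the $g_a$ in the monomial basis. The matrix of \eqref{eq:system} has entries in $\F_p[t]$ of degree less than $n$. Apply Claim~\ref{cla:rank} to $K=\F_p(t)$ with the $t$-adic valuation. The matrix has full column rank, so some square submatrix containing all the columns has determinant $\Gamma\neq0$. We have $\deg\Gamma<Ln^2$.

Let $\phi$ be the minimal polynomial of $\theta$ over $\F_p$. By Lemma~\ref{lem:smith}, $\phi^{\Delta+1}$ divides $\Gamma$. This gives $\deg\Gamma>(2Ln/\epsilon)(\epsilon n/2)=Ln^2$, a contradiction.

\emph{The second case.} Put $t=\theta$, and write the $g_a$ in the basis $\binom Xs$, $0\le s<k+\Delta$. This is a basis over both $\Q$ and $\F$. The matrix of \eqref{eq:system} now has integer entries of absolute value at most $2^{C_0n}$. Apply Claim~\ref{cla:rank} to $K=\Q$ with the $\theta$-adic valuation, whose residue characteristic is $\theta\ge n$. We obtain a square submatrix containing all the columns, with determinant $\Gamma$ satisfying
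\[
0<|\Gamma|\le\bigl(Ln\,2^{C_0n}\bigr)^{Ln}.
\]
In characteristic zero this already contradicts the existence of a nonzero solution. In characteristic $p$, Lemma~\ref{lem:smith} shows that $p^{\Delta+1}$ divides $\Gamma$. Hence $p\le(Ln\,2^{C_0n})^{2L/\epsilon}\le2^{Cn}$ for $C=2L(L+C_0)/\epsilon$, contrary to the hypothesis.
\end{proof}

\section{List Recovery and Proximity Gaps}\label{sec:lr}

In Section~\ref{sec:ld} the types were described by equalities between polynomials. We now allow arbitrary subspaces, whose description may itself involve $\theta$.

\subsection{The Inequality over Finite Fields}

\begin{theorem}\label{thm:finite}
Use the notation of Construction~\ref{con:points}. Let $\F=\F_p(\theta)$ be finite, with $p\ge n$ and $[\F:\F_p]>(Ln^2)^{TL^2+1}$. Let $k\le n$, and let $U\subseteq\F[X]_{<k}$ have dimension $b\in[L]$. Let $V_1,\ldots,V_n\subseteq U$ be subspaces with at most $T$ types, such that $V_c$ vanishes at $\alpha_c(\theta)$ for each $c$. Then
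\[
\sum_{c=1}^n\dim V_c<b(k+\epsilon n/2).
\]
\end{theorem}

\begin{proof}
Suppose that the inequality fails. Let $F^0$ be a column vector whose entries form a basis of $U$. The $\tau$-th type, of dimension $d_\tau$, is spanned by the entries of $B^0_\tau F^0$ for some $d_\tau\times b$ matrix $B^0_\tau$ of rank $d_\tau$. Write $\tau(c)$ for the type of a nonzero $V_c$.

Let $B_\tau$ be matrices of indeterminates of the same shapes. Together with $t$, their entries are coordinates on an affine space of dimension at most $TL^2+1$ over $\Omega=\overline{\F_p}$. Consider the linear system
\[
B_{\tau(c)}F(\alpha_c(t))=0\qquad(c\in[n],\ V_c\ne0)
\]
in an unknown vector $F$ of $b$ polynomials of degree less than $k$. Its matrix $M$ has $bk\le Ln$ columns, and its entries are polynomials over $\F_p$ of degree at most $n$. Let $r$ be the rank of $M$ at the point $z^0=(B^0,\theta)$. Let $\mathcal Z$ be the zero set of the minors of order $r+1$, and let $\mathcal Z_0$ be an irreducible component of $\mathcal Z$ through $z^0$, with function field $K$.

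On $\mathcal Z_0$ all minors of order $r+1$ vanish, while some minor of order $r$ is nonzero at $z^0$. Keep the unknowns outside this minor at their values in $F^0$, and solve for the rest by Cramer's rule. This gives a solution $F$ over $K$ that is regular at $z^0$ and equals $F^0$ there. Therefore the entries of $F$ are independent over $K$, and each $B_\tau$ has rank $d_\tau$ over $K$. The spans of the entries of $F$ and of the $B_\tau F$ have the same dimensions as $U$ and its types.

Assume that $t$ is not constant on $\mathcal Z_0$. Extend it to a transcendence basis of $K$ over $\Omega$. The $t$-adic valuation of the resulting rational function field extends to a discrete valuation of $K$, with residue characteristic $p$ and $v(t)>0$. The spaces just constructed then contradict Theorem~\ref{thm:abc}.

Hence $t=\theta$ on all of $\mathcal Z_0$. Since $\mathcal Z$ is defined over $\F_p$, each conjugate of $\theta$ is likewise the constant value of $t$ on some component. So $\mathcal Z$ has at least $[\F:\F_p]$ components. Its equations have degree at most $Ln^2$, and this contradicts Theorem~\ref{thm:bezout}.
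\end{proof}

\subsection{From Dimension to List Size}

Theorem~\ref{thm:finite} confines the relevant codewords to a space of constant dimension. We finish with the sampling argument of~\cite{KRSW18}. The treatment of proximity gaps is modeled on that of Goyal and Guruswami~\cite{GG25} for subspace-design codes.

Let $U\subseteq\F[X]_{<k}$ have dimension $d$. A sequence $(c_1,\ldots,c_d)\in[n]^d$ \emph{determines} $U$ if evaluation at $\alpha_{c_1},\ldots,\alpha_{c_d}$ is a bijection from $U$ to $\F^d$.

\begin{claim}\label{cla:sample}
If $S\subseteq[n]$ has size at least $k+\eta n$, then at least $(\eta n)^d$ sequences in $S^d$ determine $U$.
\end{claim}

\begin{proof}
Choose the indices one at a time. As long as some nonzero member of $U$ vanishes at the chosen points, it is nonzero at more than $\eta n$ of the points indexed by $S$. Each of these lowers the dimension of the kernel by one.
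\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Use Construction~\ref{con:points} with $\epsilon=\eta$, $L=\lceil2\ell/\eta\rceil$ and $T=(L+2)^{L+2}$. Choose $C$ so that Theorem~\ref{thm:finite} applies. The points are distinct, as in Section~\ref{sec:ld}.

\emph{List recovery.} Suppose that the list contains affinely independent polynomials $f_0,\ldots,f_L$. Let $U$ be the span of their differences. Let $V_c$ be the span of those differences $f_a-f_{a'}$ that vanish at $\alpha_c$. Each $V_c$ is determined by a partition of $\{0,\ldots,L\}$, so there are at most $T$ types. Also $\dim V_c\ge|\{a:f_a(\alpha_c)\in Z_c\}|-\ell$. Theorem~\ref{thm:finite} gives
\[
(L+1)(k+\eta n)-\ell n<L(k+\eta n/2),
\]
which is impossible since $L\eta/2\ge\ell$.

Thus the list lies in a coset of a space $U'$ of dimension $d\le L-1<2\ell/\eta$. By Claim~\ref{cla:sample}, each member of the list takes values in the sets $Z_c$ along at least $(\eta n)^d$ sequences that determine $U'$. There are at most $n^d$ such sequences, and each serves at most $\ell^d$ members. So the list has size at most $(\ell/\eta)^d$.

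\emph{Proximity gap.} Let $\mathcal B$ be the set of exceptional $z$. We may assume $|\mathcal B|\ge2$. For each $z\in\mathcal B$, fix a set $S_z$ and a polynomial $f_z$ that witness the failure, and put $p_z=(1,z,f_z)\in\F^2\oplus\F[X]_{<k}$. For $A\subseteq\mathcal B$ define
\[
U(A)=\bigl\{f:(0,0,f)\in\Span\{p_z:z\in A\}\bigr\}.
\]

Let $b=\lceil4/\eta\rceil\le L$. Suppose that some $A$ of size $b+2$ indexes linearly independent vectors, so that $\dim U(A)=b$. Put $A_c=\{z\in A:c\in S_z\}$ and $V_c=U(A_c)$. There are at most $2^{b+2}\le T$ types, and $\dim V_c\ge|A_c|-2$. Moreover $V_c$ vanishes at $\alpha_c$, because $f_z(\alpha_c)=u_{0,c}+zu_{1,c}$ for $z\in A_c$. Theorem~\ref{thm:finite} gives
\[
(b+2)(k+\eta n)-2n<b(k+\eta n/2),
\]
which is impossible since $b\eta/2\ge2$.

Hence $U'=U(\mathcal B)$ has dimension $d\le b-1<4/\eta$. The span of the $p_z$ contains vectors $(1,0,h_0)$ and $(0,1,h_1)$, and $f_z\in h_0+zh_1+U'$ for all $z\in\mathcal B$.

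Fix a sequence that determines $U'$. For $s\in\{0,1\}$, let $g_s\in h_s+U'$ be the polynomial that matches $u_s$ along it. If the sequence lies in $S_z$, then $f_z=g_0+zg_1$. As $S_z$ witnesses a failure, it contains an index $c$ with $(u_{0,c},u_{1,c})\ne(g_0(\alpha_c),g_1(\alpha_c))$. At this index
\[
\bigl(u_{0,c}-g_0(\alpha_c)\bigr)+z\bigl(u_{1,c}-g_1(\alpha_c)\bigr)=0,
\]
so $c$ determines $z$. Each determining sequence therefore lies in at most $n$ of the sets $S_z$. By Claim~\ref{cla:sample}, $|\mathcal B|(\eta n)^d\le n^{d+1}$, and so $|\mathcal B|\le n\eta^{-4/\eta}$.
\end{proof}

\end{document}
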